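\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs}

\def\pv#1{\ensuremath{{\bf #1}}}
\def\malce{\mathbin{\text{\textcircled{\scriptsize m}}}}
\def\ZZ{\mathbb Z}
\def\Ac{\mathscr A}
\def\Nc{\mathscr N}
\def\Vc{\mathscr V}
\def\Wc{\mathscr W}
\def\Hc{\mathcal H}
\def\omst{\omega+\ast}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
{\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}}
{\theoremstyle{remark}\newtheorem{Example}[Thm]{Example}}
\newtheorem*{Thm*}{Theorem}
\numberwithin{equation}{section}

\title[Complexity and Its Flow Lower Bound]{An Unbounded Gap Between Group Complexity and Its Flow Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Henckell, Rhodes and Steinberg gave an effective lower bound for the group complexity of a finite monoid and suggested that it might be tight. Its tightness at complexity one underlies the decidability proof announced by Margolis, Rhodes and Schilling. We show that it fails there, and by an arbitrary amount. There are monoids of arbitrarily large complexity that the bound cannot tell from monoids of complexity one, and that satisfy every $\kappa$-identity of complexity one. We also prove that recognizing complexity one from a multiplication table is EXPTIME-hard.
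\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
By the theorem of Krohn and Rhodes~\cite{PDT}, each finite monoid $M$ admits a division
\[M\prec A_n\wr G_n\wr A_{n-1}\wr\cdots\wr G_1\wr A_0\]
with the $G_i$ groups and the $A_i$ aperiodic. The least such $n$ is the complexity of $M$, and $\pv C_n$ denotes the pseudovariety of monoids of complexity at most $n$. The problem of computing complexity goes back to~\cite{KRannals}. Since decompositions can be enumerated, it amounts to finding an effective lower bound that is tight.

The Type~I--Type~II bound of Rhodes and Tilson~\cite{lowerbounds2} is tight for semigroups with two non-zero $\mathscr J$-classes~\cite{2J}. Rhodes showed that it is not tight in general~\cite{KernelSystems}, and Rhodes and Steinberg showed that its error is unbounded~\cite{TypeIIfalls}. Two stronger approaches have been pursued. Almeida and Steinberg~\cite{AS} introduced tameness, which asks that obstructions to a decomposition be witnessed by $\kappa$-terms, that is, by terms built from products and $(\omega-1)$-powers. Henckell, Rhodes and Steinberg~\cite{HRS} recast the Presentation Lemma~\cite{pl,aperiodic} in terms of flows. They obtained a new lower bound, which they believed might be tight. Margolis, Rhodes and Schilling~\cite{MRS1} have asserted that this bound is indeed tight for complexity one, and have made this the base of an inductive argument for the decidability of complexity~\cite{MRS2}. See~\cite{Almeida} for a recent survey.

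Our purpose is to show that both approaches miss obstructions at the very first level, and that the resulting error is unbounded.

\begin{Thm*}
For every $n\geq 2$ there is a finite group mapping monoid $M_n$ of complexity at least $n$ such that:
\begin{enumerate}
\item the lower bound of~\cite{HRS} does not certify complexity greater than one for $M_n$, nor for any of its group mapping divisors;
\item $M_n$ satisfies every $\kappa$-identity that holds in $\pv C_1$.
\end{enumerate}
The monoid $M_2$ has complexity exactly two, and its right letter mapping image belongs to $\pv C_1$.
\end{Thm*}

The monoid $M_2$ is a counterexample to the tightness assertion of~\cite{MRS1}. It also follows that no $\pv C_n$ with $n\geq 1$ is $\kappa$-tame, or even definable by $\kappa$-identities. The same construction proves that membership in $\pv C_1$ is EXPTIME-hard for monoids given by multiplication tables, whereas aperiodicity can be read off a table in polynomial time. We do not settle whether membership in $\pv C_1$ is decidable.

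The paper is arranged as follows. After recalling flows, we isolate a property of monoids, that of having a viable certificate, which implies both (1) and (2). Next we study systems of Horn clauses interpreted on automata. We exhibit one that obliges an automaton to name a number that is not the length of any run in its input. This can be done along each $\kappa$-term, but no finite automaton can do it along all words. We then translate Horn systems into monoids, and iterate the translation to obtain the theorem. The hardness result comes last.

The translation uses a cyclic group to spread a point over its orbit, as in Rhodes's Tall Fork~\cite[Section 4.14]{qtheor}. The staggering of domains that keeps the monoid small is borrowed from the smallish monoids of Margolis and Rhodes~\cite{smallish}. Iterating an example to widen a gap is the strategy of~\cite{TypeIIfalls}. Undefined terminology can be found in~\cite{qtheor}.

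\section{Flows and the Lower Bound}
Alphabets, graphs, automata and monoids (other than free monoids) are finite, and maps act on the right. Automata are non-empty and deterministic, and are partial unless called complete. A \emph{$\pv V$-automaton} is one whose transition monoid lies in the pseudovariety $\pv V$. We write $\pv A$ and $\pv G$ for the pseudovarieties of aperiodic monoids and of groups. An element $s$ is \emph{aperiodic} if $s^{\omega}=s^{\omega+1}$. A partial map is aperiodic if and only if it fixes each of its periodic points.

We have $\pv C_0=\pv A$, and the Fundamental Lemma of Complexity~\cite{flc,qtheor} gives
\begin{equation}\label{flc}
\pv C_{k+1}=\pv A\malce(\pv G\ast \pv C_k).
\end{equation}
In other words, a monoid is in $\pv C_{k+1}$ if and only if it has a relational morphism to a member of $\pv G\ast\pv C_k$ under which every element related to an idempotent is aperiodic. A subset of $M$ is \emph{$\pv V$-pointlike} if each relational morphism from $M$ to a member of $\pv V$ relates the whole subset to a single element.

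\subsection{Set-partition flows}
The material of this subsection is from~\cite{HRS}. Let $M$ be an $X$-generated group mapping monoid with distinguished $\mathscr R$-class $R$. Let $L$ be the lattice of pairs $(Y,P)$ with $Y\subseteq R$ and $P$ an equivalence relation on $Y$, ordered by inclusion in both coordinates. A \emph{point} is a pair with $|Y|=1$. A \emph{contradiction} is a pair in which some block contains two distinct $\mathscr H$-equivalent elements.

The pair $((Y,P),(Y',P'))$ is \emph{stable} for a word $u$ if $Yu\subseteq Y'$ and
\[r\mathrel P s\iff ru\mathrel{P'}su\]
for all $r,s\in Y$ on which $u$ is defined. Stable pairs for $u$ and for $u'$ compose to give stable pairs for $uu'$.

\begin{Def}[Flow]
A \emph{flow} on an automaton over $X$ is a map $F$ from its states to $L$ such that $(qF,qxF)$ is stable for $x$ whenever $qx$ is defined. It is \emph{complete} if each point lies below some $qF$, and $F$ remains a flow when the automaton is completed by a sink labelled by the bottom of $L$.
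\end{Def}

Adding a sink does not change the transition monoid, so we may always assume that a complete flow is defined on a complete automaton. We need the following form of the Presentation Lemma~\cite[Section 3]{HRS}.

\begin{Thm}[Presentation Lemma for pointlikes]\label{pl}
A subset $H\subseteq R$ is $\pv G\ast\pv V$-pointlike if and only if, for every complete flow $F$ on a $\pv V$-automaton, $H$ is contained in a block of some $qF$.
\end{Thm}

The \emph{flow monoid} $\mathsf M_0(L)$ is the least monoid of binary relations on $L$ that contains the stability relation of each letter and is closed under the operations
\begin{align*}
\overleftarrow f&=\{(\ell,\ell)\mid (\ell,\ell')\in f\ \text{for some}\ \ell'\},\\
f^{\omst}&=\{(\ell,\ell')\in f^{\omega}\mid (\ell',\ell')\in f\}.
\end{align*}
Its members are meet-closed subsets of $L\times L$. The \emph{forward-flow} $\ell\overrightarrow f$ is the second coordinate of the least pair in $f$ whose first coordinate is above $\ell$.

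\begin{Def}[Flow test]
Let $\mathscr S$ be the least order ideal of $L$ that contains the points and is closed under $\ell\mapsto\ell\overrightarrow f$ for all $f\in\mathsf M_0(L)$. We say that $(M,X)$ \emph{passes the flow test} if $\mathscr S$ contains no contradiction.
\end{Def}

The Lower Bound Theorem of~\cite[Section 5]{HRS} says that $M$ has complexity at least $k+2$ if a certain set $\mathrm{States}_k(L)$ contains a contradiction. That set is generated from the points by going down in $L$ and applying forward-flows along members of a submonoid $\mathsf M_k(L)$ of $\mathsf M_0(L)$; the vacuum operator of~\cite{HRS} is one of these members. Hence $\mathrm{States}_k(L)\subseteq\mathscr S$ for all $k$. So the Lower Bound Theorem applies at no level to a monoid that passes the flow test.

\subsection{Monomial monoids}
Let $m\geq 2$ and let $B$ be a non-empty finite set. The group $\ZZ_m$ acts on $\ZZ_m\times B$ by translating the first coordinate. A partial map of $\ZZ_m\times B$ is \emph{monomial} if it commutes with this action; it then induces a partial map of $B$. A \emph{matrix unit} is a map $(h,\beta)\mapsto(h+i,\beta')$ with domain $\ZZ_m\times\{\beta\}$.

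\begin{Def}[Monomial monoid]
A \emph{monomial monoid over $\ZZ_m$} is a monoid of monomial maps of some $\ZZ_m\times B$ containing all the matrix units. A \emph{section} is a translation-invariant partition of $\ZZ_m\times B$ that separates $(h,\beta)$ from $(h',\beta)$ whenever $h\neq h'$.
\end{Def}

If $|B|\geq2$, such a monoid $M$ is group mapping. Indeed, the elements whose image in $B$ has at most one point form a regular $0$-minimal ideal, and an element of $M$ is determined by its products with the matrix units on either side. Given $\beta_0\in B$, we take for $R$ the set of matrix units with domain $\ZZ_m\times\{\beta_0\}$, and identify it with $\ZZ_m\times B$ by evaluating at $(0,\beta_0)$. Its $\mathscr H$-classes are the sets $\ZZ_m\times\{\beta\}$, and $\ZZ_m\times\{\beta_0\}$ is a subgroup. The right letter mapping image $\mathsf{RLM}(M)$ is the monoid induced on $B$.

\section{Viable Certificates}
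A \emph{$\kappa$-term} over $X$ is built from the letters and the empty word by products and the operation $t\mapsto t^{\omega-1}$. We put $t^{\omega}=t^{\omega-1}t$. For $e\geq3$, let $t[e]$ be the word obtained from $t$ by replacing each exponent $\omega-1$ by $e!-1$. In any $X$-generated monoid, the value of $t$ is that of $t[e]$ for all large $e$. A \emph{$\kappa$-identity} is a formal equality of two $\kappa$-terms.

An \emph{$X$-graph} is a non-empty directed graph with edges labelled by letters of $X$. An automaton \emph{over} the $X$-graph $\Wc$ is an automaton together with a label-preserving graph morphism to $\Wc$.

\begin{Def}[Viable graph]
An $X$-graph $\Wc$ is \emph{viable} if, for each vertex $v$ and each finite set $T$ of $\kappa$-terms, there are an $\pv A$-automaton over $\Wc$ and a state $q$ over $v$ such that $qt$ is defined for all $t\in T$.
\end{Def}

\begin{Def}[Certificate]
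A \emph{certificate} for an $X$-generated monoid $M$ is an $X$-graph whose edges are given \emph{weights} in a finite group, such that the label of each closed path of weight $1$ is aperiodic in $M$. Here the weight of a path is the product of the weights of its edges.
\end{Def}

\begin{Lemma}\label{divisors}
If $M$ has a viable certificate, then so does each divisor of $M$, with respect to any generating set.
\end{Lemma}
\begin{proof}
Let $M'$ be an $X'$-generated quotient of a submonoid of $M$. Choose a homomorphism $\psi\colon (X')^*\to X^*$ such that $x\psi$ represents a preimage of $x$ for each $x\in X'$. Keep the vertices of the certificate, and put in an $x$-edge for each path labelled $x\psi$, with the weight of that path. This is a certificate for $M'$. Given $v$ and $T$, take an automaton that serves for $v$ and $T\psi$, and let $x$ act on it as $x\psi$. This proves viability.
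\end{proof}

\subsection{Identities}
If $\Ac$ is an automaton over $X$, then $\Ac\times M$ denotes its direct product with the right Cayley graph of $M$.

\begin{Lemma}\label{local}
Let $\Ac$ be an $\pv A$-automaton over a certificate for $M$. Then $\Ac\times M$ is a $\pv C_1$-automaton. In particular, if $\Ac$ is complete, then $M\in\pv C_1$.
\end{Lemma}
\begin{proof}
Let $G$ be the group of weights, and pull the weights back to $\Ac$. Complete $\Ac$ by a sink, giving the new edges weight $1$. Let $x$ send $(g,q)$ to $(gg',qx)$, where $g\in G$ and $g'$ is the weight of the $x$-edge at $q$. This defines a $\pv G\ast\pv A$-automaton.

Suppose that a word $u$ acts idempotently on it, and let $(q,s)$ be a periodic point of $u$ in $\Ac\times M$. Then $qu=q$, and the closed path labelled $u$ at $q$ has idempotent weight, that is, weight $1$. So $u$ is aperiodic in $M$, whence $su=s$. Thus $u$ acts aperiodically on $\Ac\times M$, and \eqref{flc} applies. If $\Ac$ is complete, then $M$ is a quotient of the transition monoid of $\Ac\times M$.
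\end{proof}

\begin{Prop}\label{identities}
A monoid with a viable certificate satisfies every $\kappa$-identity that holds in $\pv C_1$.
\end{Prop}
\begin{proof}
After substituting words for the variables, we have $\kappa$-terms $t,t'$ over $X$ that agree in all members of $\pv C_1$. Choose an $\pv A$-automaton $\Ac$ over the certificate and a state $q$ at which both are defined. Lemma~\ref{local} gives $(q,1)t=(q,1)t'$ in $\Ac\times M$. Hence $t$ and $t'$ agree in $M$.
\end{proof}

\subsection{The flow test}
The first half of the next proof adapts the usual way of extracting a presentation from a map to a group; compare~\cite{lowerbounds2,aperiodic}.

\begin{Prop}\label{passes}
A group mapping monoid with a viable certificate passes the flow test.
\end{Prop}
\begin{proof}
Let $\Wc$ be the certificate. Form the graph whose vertices are the pairs $(v,r)$ with $v$ a vertex of $\Wc$ and $r\in R$. For each $x$-edge $v\to v'$ of $\Wc$ and each $r$ with $rx\in R$, it has an edge $(v,r)\to(v',rx)$ of the same weight. Let $D$ be a strongly connected component that no edge leaves. If a path $p$ in $D$ has weight $g$, then some path in the opposite direction has weight $g^{-1}$. Indeed, if $p'$ is any return path, take $p'(pp')^{j-1}$, where $j$ is the order of the weight of $pp'$.

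Put $Y_v=\{r\mid (v,r)\in D\}$, and let $r\mathrel{P_v}s$ mean that a path of weight $1$ leads from $(v,r)$ to $(v,s)$. By the above, $\ell_v=(Y_v,P_v)$ belongs to $L$. These elements have three properties.

First, $(\ell_v,\ell_{v'})$ is stable for $x$ whenever there is an $x$-edge $v\to v'$. We have $Y_vx\subseteq Y_{v'}$ since no edge leaves $D$. The lifts $(v,r)\to(v',rx)$ and $(v,s)\to(v',sx)$ of the edge have equal weight, and so $r\mathrel{P_v}s$ if and only if $rx\mathrel{P_{v'}}sx$.

Second, each point lies below some $\ell_v$. This is because $M$ is transitive on $R$ and, by viability, every word can be read from every vertex of $\Wc$.

Third, no $\ell_v$ is a contradiction. If $r\mathrel{P_v}s$, then $s=ru$ for a word $u$ that is aperiodic in $M$. If also $r\mathrel{\mathscr H}s$, then $u$ permutes the $\mathscr H$-class of $r$ by Green's Lemma. An aperiodic permutation is trivial, so $r=s$.

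For a state $q$ over $v$, write $\ell_q=\ell_v$. We claim that each $f\in\mathsf M_0(L)$ has a $\kappa$-term $t$ such that, in every $\pv A$-automaton over $\Wc$,
\begin{equation}\label{value}
qt\ \text{is defined}\implies(\ell_q,\ell_{qt})\in f.
\end{equation}
By viability, \eqref{value} implies that
\begin{equation}\label{total}
\text{for each}\ v\ \text{there is}\ v'\ \text{with}\ (\ell_v,\ell_{v'})\in f.
\end{equation}
The claim holds for the identity and the letters, and it passes to products. Suppose that $t$ serves for $f$. Then the empty word serves for $\overleftarrow f$, by \eqref{total}. If $q'=qt^{\omega}$ is defined, then all the $qt^j$ are defined, and they equal $q'$ for large $j$ by aperiodicity. Choosing such a $j$ with $f^j=f^{\omega}$ gives $(\ell_q,\ell_{q'})\in f^{\omega}$, and $q't=q'$ gives $(\ell_{q'},\ell_{q'})\in f$. So $t^{\omega}$ serves for $f^{\omst}$, and the claim follows.

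If $\ell\leq\ell_v$, then $\ell\overrightarrow f\leq\ell_{v'}$ with $v'$ as in \eqref{total}. Thus the order ideal generated by the $\ell_v$ contains $\mathscr S$. It contains no contradiction.
\end{proof}

\section{Horn Systems}
\begin{Def}[Horn system]
A \emph{Horn system} $\Hc$ has an alphabet $\Sigma$, a finite set $V$ of \emph{variables} including a distinguished variable $\bot$, and a finite set of clauses. Its \emph{atoms} are the symbols $\mathsf v$ and $x\cdot\mathsf v$ with $\mathsf v\in V$ and $x\in\Sigma$. A \emph{clause} is an expression
\[\alpha_1\wedge\cdots\wedge\alpha_j\Rightarrow\alpha_0\]
in which $j\geq0$ and $\alpha_0,\ldots,\alpha_j$ are distinct atoms. A \emph{valuation} is a set of atoms that is closed under the clauses and omits $\bot$.
\end{Def}

The atom $x\cdot\mathsf v$ is to be read as saying that $\mathsf v$ holds after the letter $x$.

\begin{Def}[Model]
An \emph{$\Hc$-graph} is a $\Sigma$-graph with a valuation $\nu_q$ at each vertex $q$ such that, for each $x$-edge $q\to q'$ and each variable $\mathsf v$,
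\begin{equation}\label{link}
x\cdot\mathsf v\in\nu_q\iff\mathsf v\in\nu_{q'}.
\end{equation}
The members of $\nu_q$ are said to \emph{hold} at $q$. A \emph{model} of $\Hc$ is an $\Hc$-graph that is a complete automaton. It is a \emph{$\pv V$-model} if it is a $\pv V$-automaton.
\end{Def}

\subsection{The run-length system}
Let $Z$ be a monoid generated by $\Delta$. We define a system $\Hc(Z)$. Its letters are $b$, $\iota$ and $a_\delta,c_\delta$ for $\delta\in\Delta$. Put $\Gamma=\{b\}\cup\{a_\delta\mid\delta\in\Delta\}$. Its variables are $\bot$, $\mathsf K$, $\mathsf I_\ast$, $\mathsf O_\ast$ and $\mathsf I_z,\mathsf O_z$ for $z\in Z$. The clauses are as follows, for all $z\neq z'$ in $Z$, $\delta\in\Delta$ and $x\in\Gamma$:
\begin{gather}
\Rightarrow b\cdot\mathsf I_1,\qquad \mathsf I_z\Rightarrow a_\delta\cdot\mathsf I_{z\delta},\qquad \mathsf I_z\wedge\mathsf I_{z'}\Rightarrow\mathsf I_\ast;\label{inner}\\
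\Rightarrow\iota\cdot\mathsf O_1,\quad\ \mathsf O_z\Rightarrow x\cdot\mathsf O_z,\quad\ \mathsf O_z\Rightarrow c_\delta\cdot\mathsf O_{z\delta},\quad\ \mathsf O_z\wedge\mathsf O_{z'}\Rightarrow\mathsf O_\ast;\label{outer}\\
c_\delta\cdot\mathsf O_\ast\Rightarrow\mathsf K,\qquad x\cdot\mathsf K\Rightarrow\mathsf K;\label{mark}\\
a_\delta\cdot\mathsf I_\ast\wedge b\cdot\mathsf K\Rightarrow\mathsf I_\ast;\label{bet}\\
b\cdot\mathsf I_\ast\Rightarrow\mathsf O_\ast,\qquad x\cdot\mathsf O_\ast\Rightarrow\mathsf O_\ast,\qquad \iota\cdot\mathsf O_\ast\Rightarrow\bot.\label{back}
\end{gather}

By a \emph{run} of a word we mean a maximal factor consisting of letters $a_\delta$. The system follows two products in $Z$: an inner one along each run that comes after a $b$, and an outer one along the letters $c_\delta$. The variables $\mathsf I_\ast$ and $\mathsf O_\ast$ say that the automaton has lost track of these. The mark $\mathsf K$ says that it is about to give up the outer product. By \eqref{bet}, if it gives up the inner product after $n$ letters of a run, then it forfeits the mark when the run ends in $b$ at exactly that place. So to give up both products it must bet that no run has length $n$.

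\begin{Prop}\label{nomodel}
If $Z\notin\pv V$, then $\Hc(Z)$ has no $\pv V$-model.
\end{Prop}
\begin{proof}
Suppose that there is one. Since $Z$ does not divide its transition monoid, for every homomorphism $\theta\colon\Delta^*\to\Sigma^*$ there are words $u,u'$ with different values in $Z$ such that $u\theta$ and $u'\theta$ act identically.

Call a set of states \emph{terminal} if it is a minimal non-empty $\Gamma$-invariant set. Suppose that $q$ lies in a terminal set $D$ and that $\mathsf O_\ast$ holds at $qc_\delta$. We claim that $\mathsf O_\ast$ holds at $q$. Every state of $D$ leads to $q$ by a word over $\Gamma$, so $\mathsf K$ holds throughout $D$ by \eqref{mark}. Apply the first paragraph to $\theta\colon\delta\mapsto a_\delta$. By \eqref{inner}, $\mathsf I_\ast$ holds at $qb(u\theta)=qb(u'\theta)$. The path from $qb$ to this state lies in $D$, as do the $b$-successors of its states. Applying \eqref{bet} backwards along the path shows that $\mathsf I_\ast$ holds at $qb$. The claim follows from \eqref{back}.

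There is a word $w\in\Gamma^*$ that sends every state into a terminal set, since the states can be sent there one at a time. Now let $\theta$ be $\delta\mapsto wc_\delta$. By the claim and \eqref{back}, if $\mathsf O_\ast$ holds at $q(\delta\theta)$, then it holds at $q$, for any state $q$. Take $u,u'$ as in the first paragraph for this $\theta$, and let $p$ be any state. By \eqref{outer}, $\mathsf O_\ast$ holds at $p\iota(u\theta)=p\iota(u'\theta)$. Hence it holds at $p\iota$. Then $\bot$ holds at $p$, which is impossible.
\end{proof}

\subsection{Solutions along $\kappa$-terms}
\begin{Lemma}\label{runs}
For each $\kappa$-term $t$ there is a constant $K$ such that, for all $e\geq3$, every run of $t[e]$ has length at most $K$ or at least $e$.
\end{Lemma}
\begin{proof}
This is clear for letters and the empty word. A run of a product is a run of one factor, or is made of one run from each; so the constants add. Consider $t^{\omega-1}$. If $t[e]$ contains a letter other than the $a_\delta$, then a run of a power of $t[e]$ is made of at most two runs of $t[e]$, and it suffices to double the constant. Otherwise $t[e]^{e!-1}$ is empty or is a single run of length at least $e$.
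\end{proof}

\begin{Prop}\label{viablehorn}
For every $Z$ there is a viable $\Hc(Z)$-graph.
\end{Prop}
\begin{proof}
For $n\geq1$ we construct a model $\Nc_n$ that bets on the length $n$. Its states are a symbol $\top$ and the triples $(z,\sigma,\mu)$ with
\[z\in Z,\qquad \sigma\in(Z\times\{0,\ldots,n\})\cup\{\infty\},\qquad\mu\in\{0,1\}.\]
If $\sigma=(z',i)$, we call $i$ the \emph{counter}. The letter $\iota$ sends every state to $(1,(1,0),1)$. The other letters fix $\top$ and act on triples as follows:
\begin{itemize}
\item $a_\delta$ changes only $\sigma$, sending $(z',i)$ to $(z'\delta,i+1)$ if $i<n$, and sending $(z',n)$ and $\infty$ to $\infty$;
\item $b$ sets $\sigma$ to $(1,0)$ and, if the counter was $n$, sets $\mu$ to $0$;
\item $c_\delta$ sends $(z,\sigma,1)$ to $\top$ and $(z,\sigma,0)$ to $(z\delta,(1,0),1)$.
\end{itemize}
At $\top$, all variables except $\bot$ hold. At $(z,\sigma,\mu)$ the variables that hold are $\mathsf O_z$; the variable $\mathsf K$ if $\mu=1$; the variable $\mathsf I_{z'}$ if $\sigma=(z',i)$; and $\mathsf I_\ast$ together with all the $\mathsf I_{z'}$ if $\sigma=\infty$. The other atoms are determined by \eqref{link}.

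At $\top$, the conclusion of each clause holds, except for the last clause, whose hypothesis fails. At a triple, \eqref{inner}, \eqref{outer} and \eqref{mark} follow at once from the transitions, and the hypotheses in \eqref{back} all fail. If $a_\delta\cdot\mathsf I_\ast$ holds at a triple and $\mathsf I_\ast$ does not, then the counter is $n$ and so $b\cdot\mathsf K$ fails. This verifies \eqref{bet}. Thus $\Nc_n$ is a model.

Let $\Vc$ have as vertices the valuations occurring in the $\Nc_n$, with all edges permitted by \eqref{link}. The valuation at a state with counter $i$ depends on $i$ and $n$ only through whether $i=n$. So, for every $n$, each vertex of $\Vc$ occurs in $\Nc_n$ at a state that has counter $0$, counter $n$, or no counter.

Let a vertex $\nu$ and a finite set $T$ of $\kappa$-terms be given. Choose $n$ larger than the constants of Lemma~\ref{runs} for the terms in $T$. Let $q$ be a state of $\Nc_n$ with valuation $\nu$, of the kind just described. Adjoin a new state $\tilde q$ with the same valuation and outgoing edges as $q$. Then delete the $b$-edge at each old state with counter $n$. The result is an automaton $\Ac$ over $\Vc$. A word can fail to be defined at $\tilde q$ only if it has a run of length exactly $n$. Hence $\tilde q\,t[e]$ is defined for $t\in T$ and $e>n$, and so is $\tilde qt$.

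It remains to see that every non-empty word $u$ acts aperiodically on $\Ac$. No edge enters $\tilde q$, so we may ignore that state. If $u$ contains $\iota$, then its image has at most one state. If it contains some $c_\delta$ but not $\iota$, then the image of $u^2$ is $\{\top\}$, because no remaining edge lowers $\mu$. Suppose that $u\in\Gamma^*$. Then $u$ fixes $\top$ and preserves $z$ and $\mu$. If $u$ contains $b$, then it sets $\sigma$ to a constant; if not, then a power of $u$ sets $\sigma$ to $\infty$. In each case $u$ fixes its periodic points.
\end{proof}

\section{The Monoid of a Horn System}
\subsection{Clocks}
The translation needs a cyclic permutation whose applications the automaton cannot count. For aperiodic automata any permutation will do. At higher levels it is supplied by the following structure.

\begin{Def}[Clock]\label{clock}
A \emph{clock of level $k$ over $\ZZ_m$} is an $X$-generated monomial monoid $S$ on $\ZZ_m\times B$, with a base point $\beta_0\in B$, such that:
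\begin{enumerate}
\item[(C1)] for each complete $\pv C_k$-automaton over $X$, some word $w$ acts aperiodically on the automaton and satisfies $(0,\beta_0)w=(1,\beta_0)$;
\item[(C2)] $S$ has a viable certificate whose vertices $v$ carry sections $P_v$, such that $(P_v,P_{v'})$ is stable for $x$ whenever there is an $x$-edge $v\to v'$.
\end{enumerate}
\end{Def}

A word $w$ as in (C1) is not aperiodic in $S$. Applying (C1) to the Cayley graph therefore shows that a monoid satisfying (C1) is not in $\pv C_k$.

\begin{Example}\label{level0}
The group $\ZZ_m$, with one generator and $|B|=1$, is a clock of level $0$. For (C2), take a single loop, weighted by the generator, and the discrete partition.
\end{Example}

\subsection{The construction}
Fix a Horn system $\Hc$ and an integer $m\geq2$. Identify the atoms with $0,\ldots,d-1$. For a clause $C$ of the form $\alpha_1\wedge\cdots\wedge\alpha_j\Rightarrow\alpha_0$, let $p$ be the product of the first $j$ primes $p_1,\ldots,p_j$, and put
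\[\Omega_C=\ZZ_{(j+1)p^2},\qquad u_0=(j+1)p,\qquad u_i=(j+1)p^2/p_i^2\quad(1\leq i\leq j).\]
The $u_i$ are multiples of $j+1$ in $\Omega_C$. The order of $u_0$ is $p$, and that of $u_i$ is $p_i^2$ for $i\geq1$.

\begin{Lemma}\label{gate}
A set $J\subseteq\{0,\ldots,j\}$ has the form $\{i\mid u_i\in U\}$ for a subgroup $U$ of $\Omega_C$ if and only if $J\neq\{1,\ldots,j\}$.
\end{Lemma}
\begin{proof}
The elements $u_1,\ldots,u_j$ generate the subgroup of order $p^2$, which contains $u_0$. Conversely, let $J\neq\{1,\ldots,j\}$ and put $U=\langle u_i\mid i\in J\rangle$. If $i\geq1$ is not in $J$, then $p_i^2$ does not divide $|U|$, so $u_i\notin U$. If $0\notin J$, then some $i\geq1$ is also missing from $J$. Then $p_i$ does not divide $|U|$, so $u_0\notin U$.
\end{proof}

Let $\Omega$ be the disjoint union of
\[\Omega_0=\ZZ_d,\qquad\Omega_1=\{0,\ldots,d-1\}\times\ZZ_{2d}\]
and the $\Omega_C$, and put $\Xi=\ZZ_m\times\Omega$. Let $y$ be the permutation of $\Omega$ that adds $1$ in $\Omega_0$, in each $\Omega_C$, and in the second coordinate of $\Omega_1$. Lift it to $\Xi$ by leaving the $\ZZ_m$-coordinate unchanged, with the single exception
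\begin{equation}\label{twist}
(h,(\bot,2d-1))y=(h+1,(\bot,0)).
\end{equation}
Let $N$ be the order of $y$ on $\Xi$.

The truth of an atom $\alpha$ will be represented by $(\alpha,i)$ and $(\alpha,i+d)$ lying in one block. We define partial maps of $\Omega$, called \emph{gates}. They act on $\Xi$ without changing the $\ZZ_m$-coordinate.
\begin{itemize}
\item The gate $\varphi$ sends $\alpha\in\Omega_0$ to $(\alpha,0)\in\Omega_1$.
\item For $x\in\Sigma$, let $\alpha\mapsto\alpha^x$ exchange each variable $\mathsf v$ with $x\cdot\mathsf v$ and fix the other atoms. The gate $x$ sends $(\alpha,\alpha)$ to $(\alpha^x,0)$ for every atom $\alpha$. If $\alpha$ has the form $x\cdot\mathsf v$, it also sends $(\alpha,\alpha+d)$ to $(\mathsf v,d)$.
\item For a clause $C$ as above, the gate $C$ sends $(\alpha_i,\alpha_i)$ to $i\in\Omega_C$ and $(\alpha_i,\alpha_i+d)$ to $i+u_i$, for $0\leq i\leq j$.
\end{itemize}
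The gate of a clause with $j=0$ sends two points of $\Omega$ to one. All other gates are injective.

\begin{Def}[The monoid of a Horn system]
Let $S$ be a clock on $\ZZ_N\times B$, with generators $X_S$ and base point $\beta_0$. Then $M(\Hc,m,S)$ is the monomial monoid on $\Xi\times B=\ZZ_m\times(\Omega\times B)$ whose generating set $X$ consists of:
\begin{enumerate}
\item the letters $z\in X_S$, where $(\xi,\beta)z=(\xi y^i,\beta')$ if $(0,\beta)z=(i,\beta')$, and $(\xi,\beta)z$ is undefined if $(0,\beta)z$ is;
\item the gates, acting on the slice $\Xi\times\{\beta_0\}$ and undefined elsewhere;
\item all the matrix units.
\end{enumerate}
Its base point is $\beta_1=((\bot,0),\beta_0)$, and $H$ denotes its subgroup $\ZZ_m\times\{\beta_1\}$.
\end{Def}

Notice that (1) defines an action of $S$. For the rest of this section, $M=M(\Hc,m,S)$ and $k$ is the level of $S$.

\subsection{From flows to models}
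\begin{Prop}\label{sound}
If $\Hc$ has no $\pv C_k$-model, then $H$ is $\pv G\ast\pv C_k$-pointlike and $M$ satisfies {\rm (C1)} at level $k+1$.
\end{Prop}
\begin{proof}
Let $F$ be a complete flow on a complete $\pv C_k$-automaton over $X$, and write $qF=(Y_q,\sim_q)$. Identify $\Xi$ with the slice $\Xi\times\{\beta_0\}$, and $\Omega$ with $\{0\}\times\Omega\subseteq\Xi$. By (C1) for $S$, there is a word $w$ over $X_S$ that acts aperiodically on the automaton and acts as $y$ on $\Xi$. Let $\bar w$ be a positive power of $w$ that is idempotent on the automaton and trivial on $\Xi$. Every state of the form $q\bar w$ is fixed by $w$. At a state $q$ fixed by $w$, both $Y_q\cap\Xi$ and the restriction of $\sim_q$ to it are $y$-invariant.

Call $q$ \emph{full} if $qw=q$ and $\Omega_1\subseteq Y_q$. Some $Y_q$ meets $\Omega_0$. Then $Y_{q\bar w}$ contains $\Omega_0$, and $q\bar w\varphi\bar w$ is full. The image of each gate $x\in\Sigma$ contains all the $(\alpha,0)$, so $qx\bar w$ is full whenever $q$ is. Hence the full states form a complete $\pv C_k$-automaton over $\Sigma$, with $x$ acting as $x\bar w$. For $q$ full, put
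\[\nu_q=\{\alpha\mid(\alpha,0)\sim_q(\alpha,d)\}=\{\alpha\mid(\alpha,\alpha)\sim_q(\alpha,\alpha+d)\};\]
the two sets agree by $y$-invariance.

If $\alpha=x\cdot\mathsf v$, then $x\bar w$ sends $(\alpha,\alpha)$ and $(\alpha,\alpha+d)$ to $(\mathsf v,0)$ and $(\mathsf v,d)$. So stability yields \eqref{link}. Next let $C$ be a clause and put $q'=qC\bar w$. Then $Y_{q'}$ contains $\Omega_C$, and $\sim_{q'}$ partitions $\Omega_C$ into the cosets of a subgroup $U$. Stability shows that $\alpha_i\in\nu_q$ if and only if $u_i\in U$. By Lemma~\ref{gate}, $\nu_q$ is closed under $C$.

As there is no $\pv C_k$-model, we must have $\bot\in\nu_q$ for some full $q$. Thus $\xi\sim_q\xi y^d$ for $\xi=(\bot,0)$, and so the whole $y^d$-orbit of $\xi$ lies in one block. By \eqref{twist}, this orbit contains $H$. Theorem~\ref{pl} shows that $H$ is $\pv G\ast\pv C_k$-pointlike.

Now let $T\in\pv C_{k+1}$ be the transition monoid of an automaton over $X$. Relate $M$ to $T$ by pairing the values of each word, and follow this by a relational morphism from $T$ to a member of $\pv G\ast\pv C_k$ as in \eqref{flc}. The composite relates all of $H$ to one element. As $H$ is a group, it relates all of $H$ to the idempotent power of that element. Hence the generator $(1,\beta_1)$ of $H$ is represented by a word that is aperiodic in $T$. This is (C1).
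\end{proof}

\subsection{From models to certificates}
Let $\pi$ be a $y$-invariant partition of $\Xi$ (or of $\Omega$), and let $P$ be a section of $\ZZ_N\times B$. Define $\pi\otimes P$ on $\Xi\times B$ (or on $\Omega\times B$) by declaring $(\xi,\beta)$ and $(\xi',\beta')$ to be related if
\[(0,\beta)\mathrel P(i,\beta')\quad\text{and}\quad\xi y^i\mathrel\pi\xi'\quad\text{for some}\ i\in\ZZ_N.\]

\begin{Lemma}\label{tensor}
The relation $\pi\otimes P$ is an equivalence relation that restricts to $\pi$ on each slice. If $(P,P')$ is stable for $z\in X_S$, then so is $(\pi\otimes P,\pi\otimes P')$.
\end{Lemma}
\begin{proof}
The invariance of $\pi$ and $P$ gives symmetry and transitivity. If $\beta=\beta'$, then only $i=0$ can occur, as $P$ is a section. Suppose that $(0,\beta)z=(j,\gamma)$ and $(0,\beta')z=(j',\gamma')$. Then
\begin{align*}
(0,\beta)\mathrel P(i,\beta')&\iff(0,\gamma)\mathrel{P'}(i+j'-j,\gamma'),\\
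\xi y^i\mathrel\pi\xi'&\iff(\xi y^j)y^{i+j'-j}\mathrel\pi\xi'y^{j'},
\end{align*}
which proves stability.
\end{proof}

Let $\Wc$ be the certificate for $S$ given by (C2), and let $\Vc$ be an $\Hc$-graph. The $X$-graph $\Vc\times\Wc$ has the pairs of vertices as its vertices. A letter of $\Sigma$ follows an edge of $\Vc$ and fixes the second coordinate. A letter of $X_S$ follows an edge of $\Wc$ and fixes the first. Each other letter labels a loop at every vertex.

\begin{Prop}\label{complete}
The graph $\Vc\times\Wc$ can be weighted so as to be a certificate for $M$. If $\Vc$ is viable, then $M$ satisfies {\rm (C2)}.
\end{Prop}
\begin{proof}
We first attach sections to the vertices. For a valuation $\nu$, define a partition of $\Omega$ as follows. It is discrete on $\Omega_0$. On $\Omega_1$, its non-singleton blocks are the sets $\{(\alpha,i),(\alpha,i+d)\}$ with $\alpha\in\nu$. On $\Omega_C$, its blocks are the cosets of a subgroup $U$ such that $u_i\in U$ if and only if $\alpha_i\in\nu$; this exists by Lemma~\ref{gate}. Let $\pi_\nu$ be its product with the discrete partition of $\ZZ_m$. Since $\bot\notin\nu$, this partition of $\Xi$ is $y$-invariant in spite of \eqref{twist}. To the vertex $(q,v)$ attach $\pi_{\nu_q}\otimes P_v$. It is translation-invariant, and hence is a section by Lemma~\ref{tensor}.

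These sections are stable along all edges. For letters of $X_S$ this is Lemma~\ref{tensor}. Any pair of sections is stable for a matrix unit. For the gates we may work in the slice $\Xi$. The gate $\varphi$ sends pairwise unrelated points to pairwise unrelated points. Two distinct points in the domain of $x\in\Sigma$ can be related, or have related images, only if they are $(h,(\alpha,\alpha))$ and $(h,(\alpha,\alpha+d))$ with $\alpha=x\cdot\mathsf v$. For these, stability is \eqref{link}. For a clause $C$, points belonging to different $\alpha_i$ are unrelated, and so are their images, because $U$ can be taken to consist of multiples of $j+1$. The two points belonging to $\alpha_i$ are related if and only if $\alpha_i\in\nu$, and their images are related if and only if $u_i\in U$.

Next attach to $(q,v)$ the partition $\varepsilon\otimes P_v$ of $\Omega\times B$, where $\varepsilon$ is equality on $\Omega$. By Lemma~\ref{tensor}, these partitions are stable along the edges labelled by letters of $X_S$ or by injective gates.

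An edge along which a family of partitions of a set $E$ is stable induces a partial injection from blocks to blocks. We extend it to a permutation of the power set of $E$. Now weight each edge by a triple:
\begin{enumerate}
\item its weight in $\Wc$ if its letter is in $X_S$, and $1$ otherwise;
\item the permutation obtained from the $\varepsilon\otimes P_v$ if its letter is in $X_S$ or is an injective gate, and $1$ otherwise;
\item the permutation obtained from the $\pi_{\nu_q}\otimes P_v$.
\end{enumerate}

Let $u$ label a closed path of weight $1$ at $(q,v)$. If $u\in X_S^*$, then $u$ is aperiodic in $S$ by (1), and hence in $M$. Otherwise, let $r$ be a periodic point of $u$. We show that $ru=r$, one coordinate at a time. Both $r$ and $ru$ lie in the image of $u$. The last letter of $u$ outside $X_S$ has its image in one slice, and letters of $X_S$ send slices to slices. So $r$ and $ru$ have the same $B$-coordinate.

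If $u$ contains a matrix unit or a non-injective gate, then its image in $\Omega\times B$ is a single point. If not, then by (2) the projections of $r$ and $ru$ to $\Omega\times B$ lie in one block of $\varepsilon\otimes P_v$, and such a block meets a slice at most once. In either case $r$ and $ru$ have the same projection to $\Omega\times B$. By (3) they lie in one block of a section, so $ru=r$. Thus $u$ is aperiodic in $M$, and we have a certificate.

Finally, suppose that $\Vc$ is viable, and let a vertex $(q,v)$ and a finite set $T$ of $\kappa$-terms be given. Erase from the terms all letters outside $\Sigma$, and choose an $\pv A$-automaton over $\Vc$ that serves for $q$ and the resulting terms. Do the same for $X_S$, $\Wc$ and $v$. In each automaton let the erased letters act as the identity. The direct product is an $\pv A$-automaton over $\Vc\times\Wc$ that serves for $(q,v)$ and $T$.
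\end{proof}

\section{The Gap Theorem}
\begin{Prop}\label{clocks}
For all $k\geq0$ and $m\geq2$ there is a clock of level $k$ over $\ZZ_m$. If $k\geq1$, it can be chosen to be group mapping, with a $\pv G\ast\pv C_{k-1}$-pointlike subgroup of order $m$.
\end{Prop}
\begin{proof}
We use induction on $k$, for all $m$ at once, starting from Example~\ref{level0}. Assume the statement for $k$, and let $m\geq2$. Let $Z$ be a clock of level $k$ over $\ZZ_2$, so that $Z\notin\pv C_k$. The system $\Hc(Z)$ and the integer $m$ determine $N$. Let $S$ be a clock of level $k$ over $\ZZ_N$, and put $M=M(\Hc(Z),m,S)$. By Propositions~\ref{nomodel} and~\ref{sound}, $M$ satisfies (C1) at level $k+1$ and has the required subgroup. By Propositions~\ref{viablehorn} and~\ref{complete}, it satisfies (C2).
\end{proof}

We can now prove the main result of the paper.

\begin{Thm}[Gap Theorem]\label{gap}
For every $n\geq2$ there is a group mapping monoid $M_n$ of complexity at least $n$ such that:
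\begin{enumerate}
\item every group mapping divisor of $M_n$ passes the flow test, with respect to every generating set;
\item $M_n$ satisfies every $\kappa$-identity that holds in $\pv C_1$.
\end{enumerate}
Moreover, $M_2$ has complexity exactly two and $\mathsf{RLM}(M_2)\in\pv C_1$.
\end{Thm}
\begin{proof}
Let $M_n$ be the clock of level $n-1$ over $\ZZ_2$ constructed above. By (C1), it is not in $\pv C_{n-1}$. By (C2), it has a viable certificate. So (1) follows from Lemma~\ref{divisors} and Proposition~\ref{passes}, and (2) follows from Proposition~\ref{identities}.

We have $M_2=M(\Hc(\ZZ_2),2,\ZZ_N)$. Each of its generators acts on $\Omega$ injectively or with one-point image. Take a single vertex with a loop for each generator. Weight the injective generators by permutations of $\Omega$ extending them, and the others by $1$. A word of weight $1$ acts on $\Omega$ as a partial identity or has at most one point in its image. Hence this is a certificate for $\mathsf{RLM}(M_2)$, and $\mathsf{RLM}(M_2)\in\pv C_1$ by Lemma~\ref{local}. The complexity of a group mapping monoid exceeds that of its right letter mapping image by at most one~\cite[Chapter 4]{qtheor}, so $M_2\in\pv C_2$.
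\end{proof}

Among the requirements for a pseudovariety $\pv V$ to be $\kappa$-tame~\cite{AS} is that each two-element $\pv V$-pointlike subset of an $X$-generated monoid consist of the values of two $\kappa$-terms that agree over $\pv V$.

\begin{Cor}
Let $n\geq1$. No pseudovariety between $\pv C_1$ and $\pv C_n$ is defined by $\kappa$-identities, and no pseudovariety between $\pv G\ast\pv A$ and $\pv C_n$ is $\kappa$-tame.
\end{Cor}
\begin{proof}
If $\pv C_1\subseteq\pv V\subseteq\pv C_n$, then $M_{n+1}$ satisfies the $\kappa$-identities of $\pv V$ but is not in $\pv V$. Suppose that $\pv G\ast\pv A\subseteq\pv V\subseteq\pv C_n$ and that $\pv V$ is $\kappa$-tame. By Proposition~\ref{clocks}, $M_{n+2}$ has a $\pv V$-pointlike subgroup of order two. Its identity and its generator are then the values of $\kappa$-terms $s$ and $t$ that agree over $\pv G\ast\pv A$. The term $u=s^{\omega-1}t$ is idempotent over $\pv G\ast\pv A$, so $u^{\omega+1}=u^{\omega}$ holds in $\pv C_1$ by \eqref{flc}. This identity fails in $M_{n+2}$, contrary to Theorem~\ref{gap}.
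\end{proof}

\section{Application: The Hardness of Complexity One}
For a Horn system $\Hc$, put $M(\Hc)=M(\Hc,2,\ZZ_N)$, using the clock of Example~\ref{level0}. This monoid acts on $\Xi$ and is generated by $y$, the gates and the matrix units.

\begin{Prop}\label{reduction}
The monoid $M(\Hc)$ belongs to $\pv C_1$ if and only if $\Hc$ has an $\pv A$-model. For systems whose clauses have at most three hypotheses, the multiplication table of $M(\Hc)$ can be computed in polynomial time.
\end{Prop}
\begin{proof}
If there is no $\pv A$-model, then $M(\Hc)\notin\pv C_1$ by Proposition~\ref{sound}. If $\Vc$ is an $\pv A$-model, then the certificate of Proposition~\ref{complete} is itself a complete $\pv A$-automaton, and Lemma~\ref{local} applies.

With at most three hypotheses the $\Omega_C$ have bounded size, so $|\Omega|$, $|X|$ and $N$ are polynomially bounded. It suffices to bound $|M(\Hc)|$ by a polynomial, since the elements can then be listed by multiplying by generators. Words with at most one letter other than $y$ give at most $N+|X|N^2$ elements.

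We claim that any other word is defined on at most two points of $\Omega$. Such a word begins with $y^ixy^jx'$, where $x,x'\neq y$. The claim is clear if $x$ is a matrix unit or a non-injective gate. So let $x$ be an injective gate. The claim is again clear if $x'$ is a matrix unit. If $x'$ is a gate, then a point of the image of $x$ on which $y^jx'$ is defined must be $(\alpha,0)$ or $(\alpha,d)$ with $\alpha\equiv j\pmod d$. This proves the claim. There are at most $(2|\Omega|^2+1)^2$ monomial maps with such a domain.
\end{proof}

\begin{Thm}[Hardness Theorem]
Deciding whether a group mapping monoid, given by its multiplication table, has complexity one is EXPTIME-hard under polynomial-time reductions. In particular, it cannot be done in polynomial time.
\end{Thm}
\begin{proof}
Each language in EXPTIME is accepted by an alternating Turing machine in polynomial space~\cite{CKS}. We may assume that all computation paths halt, and that each configuration has a $0$-successor and a $1$-successor, a halting configuration being its own successor. Given an input, write configurations as words of one polynomial length, recording the state in the symbol under the head. Each symbol of a successor is then determined by at most three adjacent symbols.

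Take $\Sigma=\{0,1,\iota\}$. The variables are $\bot$, $\mathsf A$, and $\mathsf C_{i,\gamma}$ for each position $i$ and symbol $\gamma$. The clauses are:
\begin{itemize}
\item $\Rightarrow\iota\cdot\mathsf C_{i,\gamma}$, if the initial configuration has $\gamma$ in position $i$;
\item $\mathsf C_{i-1,\gamma_1}\wedge\mathsf C_{i,\gamma_2}\wedge\mathsf C_{i+1,\gamma_3}\Rightarrow x\cdot\mathsf C_{i,\gamma}$, for $x\in\{0,1\}$, if $\gamma_1\gamma_2\gamma_3$ produces $\gamma$ in the $x$-successor (omitting the missing neighbour at either end);
\item $\mathsf C_{i,\gamma}\Rightarrow\mathsf A$, if $\gamma$ records an accepting state;
\item $\mathsf C_{i,\gamma}\wedge x\cdot\mathsf A\Rightarrow\mathsf A$, for $x\in\{0,1\}$, if $\gamma$ records an existential state;
\item $\mathsf C_{i,\gamma}\wedge0\cdot\mathsf A\wedge1\cdot\mathsf A\Rightarrow\mathsf A$, if $\gamma$ records a universal state;
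\item $\iota\cdot\mathsf A\Rightarrow\bot$.
\end{itemize}

Suppose that the machine accepts, and let $q$ be a state of a model. For $u\in\{0,1\}^*$, the variables describing the configuration reached by $u$ hold at $q\iota u$. Induction up an accepting tree shows that $\mathsf A$ holds at $q\iota$. So $\bot$ holds at $q$, and there is no model.

Suppose that the machine rejects. Take as states the reachable configurations. Let $0$ and $1$ act by passing to successors, and let $\iota$ return to the initial configuration. At each configuration let the variables describing it hold, together with $\mathsf A$ if the machine accepts from it. This is a model. A word containing $\iota$ acts as a constant, and the periodic points of any other non-empty word are halting configurations, which are fixed. So it is an $\pv A$-model.

By Proposition~\ref{reduction}, $M(\Hc)\in\pv C_1$ if and only if the machine rejects. As $M(\Hc)$ is never aperiodic and EXPTIME is closed under complement, this proves hardness. The last assertion follows from the time hierarchy theorem.
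\end{proof}

\end{document}
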